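\documentclass[12pt]{amsart}
\usepackage{amsfonts, amssymb, fullpage, enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{qn}[equation]{Question}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lead}{lead}
\newcommand{\sat}{{\rm sat}}
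\newcommand{\Fp}{{\mathbb F_p}}
\newcommand{\Fq}{{\mathbb F_q}}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fz}{\mathfrak z}

\title{Saturation and unipotent elements of small degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20G40 (20C20, 20G15)}
\keywords{Saturation; Nori's theorem; quadratic pairs; finite groups of Lie type; $G$-complete reducibility}

\begin{document}

\begin{abstract}
Let $\Gamma\subseteq\GL_n(\Fp)$ be generated by elements $u$ with $(u-1)^d=0$, and let $H$ be the algebraic group generated by the corresponding one-parameter subgroups $t\mapsto u^t$. Our first main theorem identifies $\Gamma/O_p(\Gamma)$ with the subgroup of $(H/R_u(H))(\Fp)$ generated by unipotent elements, provided $p\ge Cd$ for an absolute constant $C$. There is no condition on $n$. For such primes, this extends Thompson's recognition of groups of Lie type from quadratic elements to elements of degree $d$. Our second main theorem is Nori's correspondence for an arbitrary reductive group, under a bound on $p$ that is linear in the Coxeter number. Both bounds are optimal up to the value of $C$. The proofs do not use the classification of finite simple groups. They rest on a lower bound for orbit sizes, obtained by the polynomial method.
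\end{abstract}

\maketitle

\section{Introduction and main results}
\label{sec:intro}

Let $p$ be a prime and let $k$ be an algebraic closure of $\Fp$. The \emph{degree} of a unipotent matrix $u$ is the least $d$ such that $(u-1)^d=0$. If $d\le p$, then $u$ lies on the one-parameter subgroup $t\mapsto u^t:=\exp(t\log u)$. Adjoining these subgroups to a linear group is the process of \emph{saturation}, due to Nori \cite{nori} and Serre \cite{serre1}, \cite{serre2}. For a finite group $\Gamma$, write $\Gamma^+$ for the subgroup generated by its $p$-elements and $O_p(\Gamma)$ for its largest normal $p$-subgroup.

Nori proved that if $p$ is large enough in terms of $n$, then every subgroup $\Gamma$ of $\GL_n(\Fp)$ satisfies $\Gamma^+=\Gamma^\sat(\Fp)^+$ \cite[Thm.~B]{nori}. Bate, B\"ohm, Litterick, Martin and R\"ohrle \cite[Thm.~1.6]{BBLMR} consider a simple algebraic group and primes as small as its Coxeter number. They show that a saturated connected reductive subgroup can be recovered by saturating its finite group of Lie type. In the opposite direction one starts with a finite group of unknown structure and has to prove that it is of Lie type. Two questions arise.

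\begin{qn}
\label{qn:size}
How large must $p$ be for $\Gamma^+$ to be recovered from the saturation of $\Gamma$?
\end{qn}

\begin{qn}
\label{qn:dim}
Does the dimension matter, or only the degrees of a set of generators?
\end{qn}

Our first main result answers Question~\ref{qn:dim}, modulo unipotent radicals. Throughout the paper, $C$ denotes the absolute constant $\exp(10^{10})$. We have not tried to optimise it.

\begin{thm}
\label{thm:main}
Let $V$ be a finite-dimensional vector space over $\Fp$, and let $\Gamma\subseteq\GL(V)$ be generated by a set $\mathcal U$ of unipotent elements of degree at most $d$. Let $H$ be the algebraic group generated by the elements $u^t$ for $u\in\mathcal U$ and $t\in k$. Suppose $p\ge Cd$. Then the projection $H\to H/R_u(H)$ induces an isomorphism
\[
\Gamma/O_p(\Gamma)\ \cong\ (H/R_u(H))(\Fp)^+ .
\]
\end{thm}

\noindent Here $\dim V$ may be arbitrarily large compared with $p$, and $\Gamma$ may contain unipotent elements of arbitrarily large order.

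\begin{cor}
\label{cor:lie}
Let $\Gamma$ be a finite linear group over a field of characteristic $p$.
\begin{enumerate}[label=\rm(\roman*)]
\item If $\Gamma$ is generated by unipotent elements of degree at most $p/C$, then $\Gamma/O_p(\Gamma)$ is a central product of quasisimple groups of Lie type in characteristic $p$.
\item If $O_p(\Gamma)=1$ and $\Gamma$ has no subnormal quasisimple subgroup of Lie type in characteristic $p$, then every element of order $p^a$ has degree greater than $p^a/2C$.
\end{enumerate}
\end{cor}

\noindent For generators of degree $2$, the conclusion of (i) holds for all $p\ge5$, by Thompson's theorem on quadratic pairs \cite{thompson}, \cite{ho}. Part (ii) extends Theorem~B of Hall and Higman \cite{HH} beyond $p$-soluble groups, at the cost of a constant factor.

Our second main result answers Question~\ref{qn:size} up to a constant, and it includes the unipotent radical. Let $h(G)$ be the largest Coxeter number of a simple factor of the reductive group $G$, with $h(G)=1$ for a torus. Saturation in $G$ is recalled in Section~\ref{sub:log}.

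\begin{thm}
\label{thm:nori}
Let $G$ be a connected reductive group over $\Fp$. Suppose $p\ge C\,h(G)$.
\begin{enumerate}[label=\rm(\roman*)]
\item Every subgroup $\Gamma$ of $G(\Fp)$ satisfies $\Gamma^\sat(\Fp)^+=\Gamma^+$ and $R_u(\Gamma^\sat)(\Fp)=O_p(\Gamma)$.
\item The maps $\Gamma\mapsto\Gamma^\sat$ and $K\mapsto K(\Fp)^+$ are inverse bijections between the subgroups of $G(\Fp)$ generated by unipotent elements and the saturated $\Fp$-subgroups of $G$ generated by unipotent elements.
\end{enumerate}
\end{thm}

\noindent Weil restriction does not change $h(G)$, so Theorem~\ref{thm:nori} applies over every finite field of characteristic $p$ with the same bound. Recall that a subgroup of $G$ is \emph{$G$-completely reducible} if it lies in a Levi subgroup of each parabolic subgroup containing it \cite{serre2}.

\begin{cor}
\label{cor:cr}
Let $G$ be a connected reductive group over $k$. Suppose $p\ge C\,h(G)$. Then a finite subgroup $\Gamma$ of $G$ is $G$-completely reducible if and only if $O_p(\Gamma)=1$.
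\end{cor}

Both theorems are false with $1$ in place of $C$; see Example~\ref{ex:alt}.

None of our proofs uses the classification of finite simple groups. Nori's proof also avoids it, but gives no explicit bound on $p$. The same is true of the structure theorem of Larsen and Pink \cite{LP}, which Bajpai and Dona \cite{BD} made explicit with the constant $n^{n^{2^{23}n^{10}}}$. A bound linear in $n$ was obtained by Feit \cite{feit} for groups with cyclic Sylow $p$-subgroups.

With the classification, much better constants are available when $\dim V<p$. Guralnick \cite{guralnick} proved Corollary~\ref{cor:cr} for $\GL_n$ when $p\ge n+2$, and his results also give the case $G=\GL_n$, $O_p(\Gamma)=1$ of Theorem~\ref{thm:nori}(i). In those cases our contribution is the removal of the classification. In unbounded dimension, the degrees of $p$-elements of the known quasisimple groups are being determined family by family, with sharp bounds; see \cite{TZ1}, \cite{TZ2} and \cite[Problem~28]{zalesski}. We know of no earlier version of Theorem~\ref{thm:main} for general $d$.

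The main tool is Theorem~\ref{thm:orbit}, a lower bound for the size of an adjoint orbit. Nori also proceeds by showing that $\Gamma$ is large. The new feature of our bound is that, apart from a power of $d$, the loss is only exponential in the dimension of the Lie algebra. The proof adapts the method of multiplicities of Dvir, Kopparty, Saraf and Sudan \cite{DKSS} from the finite field Kakeya problem; see also \cite{EOT} for curves in place of lines. In a minimal counterexample to Theorem~\ref{thm:main}, one application of the bound produces an element of degree about $\log p$, and a second produces an element with a large fixed space. Such an element allows us to conclude by induction.

\bigskip
Section~\ref{sec:prelim} collects the background on algebraic groups, and Section~\ref{sec:orbits} proves the orbit bound. In Section~\ref{sec:radical} we show how to pass from $H/R_u(H)$ to $H$. Section~\ref{sec:simple} treats simple groups, and the results above are deduced in Section~\ref{sec:proofs}.

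\section{Preliminaries}
\label{sec:prelim}

We assume $p\ge7$. Algebraic groups are smooth and linear, and are identified with their $k$-points. For an $\Fp$-space $V$ we put $V_k=V\otimes k$. For a connected group $H$ we put $\bar H=H/R_u(H)$. A \emph{maximal unipotent subgroup} is the unipotent radical of a Borel subgroup.

\subsection{Groups over \texorpdfstring{$\Fp$}{Fp}}
We use the following standard facts; see \cite[\S16]{borel}, \cite{steinberg} and \cite[Ch.~2]{GLS}. Let $H$ be a connected $\Fp$-group.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} The map $H(\Fp)\to\bar H(\Fp)$ is onto, and $|H(\Fp)|\le(p+1)^{\dim H}$. There is a maximal unipotent subgroup $N$ defined over $\Fp$, and $N(\Fp)$ is a Sylow $p$-subgroup of $H(\Fp)$, of order $p^{\dim N}$.

\item\label{F2} Let $H$ be semisimple, with simply connected cover $\tilde H$. Then $H(\Fp)^+$ is the image of $\tilde H(\Fp)$. It is a central product of quasisimple groups of Lie type in characteristic $p$, and has no non-trivial normal $p$-subgroup. As $\dim H\le3\dim N$, its order is at most $|N(\Fp)|^4$.

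\item\label{F3} An adjoint $\Fp$-simple group $S$ is a Weil restriction $R_{\Fq/\Fp}S_0$, with $S_0$ absolutely simple. The group $S(\Fp)^+$ is simple and contains a non-trivial quotient of $\SL_2(q)$. It is generated by the $\Fp$-points of the unipotent radicals of any two opposite proper parabolic $\Fp$-subgroups. The Lie algebra
\[
L(S):=[\Lie S,\Lie S](\Fp)
\]
is simple and contains the nilpotent elements of $\Lie(S)(\Fp)$. It is a faithful $S$-module, irreducible over $\Fp$.

\item\label{F4} If $S$ and $S'$ are adjoint and $\Fp$-simple, then every isomorphism $S(\Fp)^+\to S'(\Fp)^+$ is induced by an $\Fp$-isomorphism $S\to S'$ \cite[Thms.~2.2.10, 2.5.1]{GLS}. Note that field automorphisms become algebraic after Weil restriction.
\end{enumerate}

\subsection{The logarithm}
\label{sub:log}
Let $G$ be a connected reductive $\Fp$-group, put $h=h(G)$, and suppose $p>2h$. There is a $G$-equivariant $\Fp$-isomorphism $\log$ from the unipotent variety of $G$ to the nilpotent variety of $\Lie G$, with inverse $\exp$. It identifies each maximal unipotent subgroup $N$ with $\Lie N$ under the Baker--Campbell--Hausdorff law, and its tangent map on $N$ is the identity. For nilpotent $X$ we have
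\[
(\ad X)^{2h-1}=0,\qquad \Ad(\exp X)=\exp(\ad X).
\]
See \cite[Part~II]{serre1} and \cite{BDP}. For general linear groups and their Weil restrictions these maps are the usual truncated series. By Lazard's correspondence \cite{lazard}, $\log$ takes subgroups of $N(\Fp)$ to Lie subalgebras over $\Fp$, and normal subgroups of a subgroup to ideals of its Lie algebra.

Put $u^t=\exp(t\log u)$. A closed subgroup is \emph{saturated} if, with each unipotent element $u$, it contains all the $u^t$. The smallest saturated subgroup containing $\Gamma$ is denoted by $\Gamma^\sat$.

\subsection{Systems of one-parameter subgroups}

\begin{defn}
Let $d\le p$. Let $H$ be an $\Fp$-group generated by the images of a family of $\Fp$-homomorphisms $\varphi\colon\Ga\to H$, and let $\Gamma$ be generated by the elements $\varphi(1)$. We call $(H,\Gamma)$ a \emph{$d$-system} if, for each $\varphi$ in the family, the tangent vector $X=\varphi'(0)$ satisfies
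\[
(\ad X)^d=0,\qquad \Ad\varphi(t)=\exp(t\ad X).
\]
The system is \emph{full} if $\Gamma$ maps onto $\bar H(\Fp)^+$. A rational $H$-module has \emph{degree at most $b$} if each $\varphi(t)$ acts on it by a polynomial in $t$ of degree at most $b$.
\end{defn}

In the rest of this section $(H,\Gamma)$ is a $d$-system. Then $H$ is connected and $\bar H$ is semisimple. Let $\tilde H$ be the simply connected cover of $\bar H$.

\begin{lem}
\label{lem:dense}
In a module of degree less than $p$, every $\Gamma$-stable subspace is $H$-stable.
\end{lem}

\begin{proof}
Such a subspace is stable under $\varphi(t)$ for $t\in\Fp$, and hence for all $t$ by interpolation.
\end{proof}

\begin{lem}
\label{lem:factors}
Let $S$ run over the $\Fp$-simple factors of the adjoint group of $\bar H$, and let $\Gamma_S$ be the image of $\Gamma$ in $S$.
\begin{enumerate}[label=\rm(\roman*)]
\item The group $\Gamma_S$ is irreducible on $L(S)$. It is generated by elements acting as $\exp(\ad X)$, where $X\in L(S)$ and $(\ad X)^d=0$.
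\item If $\Gamma_S=S(\Fp)^+$ for every $S$, then the system is full.
\end{enumerate}
\end{lem}

\begin{proof}
(i). The image of $\Lie H$ in $\Lie S$ contains the root spaces, hence contains $L(S)_k$. The image of $\varphi'(0)$ is nilpotent, so lies in $L(S)$. Now use \ref{F3} and Lemma~\ref{lem:dense}.

(ii). Suppose $\Gamma$ does not map onto the product of the non-abelian simple groups $S(\Fp)^+$. Then its image in the product of some two of them is the graph of an isomorphism. By \ref{F4} we obtain an isomorphism of $\Gamma$-modules $L(S)\to L(S')$. Its graph is $H$-stable by Lemma~\ref{lem:dense}, which is impossible since $H$ maps onto $S\times S'$. So the image of $\Gamma$ supplements the centre of the perfect group $\bar H(\Fp)^+$, and is the whole group.
\end{proof}

Fix a maximal torus and a Borel subgroup containing it in $\tilde H$, both defined over $\Fp$. For a weight $\mu$ put $\|\mu\|=\max_\beta|\langle\mu,\beta^\vee\rangle|$, where $\beta$ runs over the roots.

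\begin{lem}
\label{lem:weights}
Let $M$ be an $H$-module of degree at most $b$.
\begin{enumerate}[label=\rm(\roman*)]
\item Every weight $\mu$ of $\tilde H$ on a composition factor of $M$ satisfies $\|\mu\|\le6b$.
\item Suppose the system is full and $H$ is not unipotent. Then there is a non-trivial $\Fp$-cocharacter $\tau$ of $H$ such that $\tau(\mathbb F_p^\times)\subseteq\Gamma$ and the weights of $\tau$ on $M$ lie in $[-6b,6b]$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $I$ be the set of simple roots of one $\Fp$-simple factor of $\tilde H$, and let $\lambda$ be the highest weight of a composition factor of $M$. We claim that
\begin{equation}
\label{eq:weights}
\sum_{\alpha\in I}\langle\lambda,\alpha^\vee\rangle\le b .
\end{equation}
Each $\varphi$ lifts to $\tilde H$, since $\tilde H\to\bar H$ is an isomorphism on maximal unipotent subgroups. Choose $\varphi$ with non-trivial projection to the given factor. As $\varphi$ is defined over $\Fp$, it projects non-trivially to each simple factor of that factor over $k$.

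For dominant $\mu$, let $v_\mu$ be a highest weight vector of the simple module of highest weight $\mu$, and let $f_\mu(g)$ be the coefficient of $v_\mu$ in $gv_\mu$. Evaluating on the big cell gives $f_\lambda=\prod_\alpha f_{\omega_\alpha}^{\langle\lambda,\alpha^\vee\rangle}$, where the $\omega_\alpha$ are the fundamental weights. The two-sided translates of $f_{\omega_\alpha}$ span the matrix coefficients of the corresponding simple module. So for generic $g,g'\in\tilde H$ all the polynomials $f_{\omega_\alpha}(g\varphi(t)g')$ are non-zero, and those with $\alpha\in I$ are non-constant. Since $f_\lambda(g\varphi(t)g')$ has degree at most $b$, we get \eqref{eq:weights}.

(i). The coefficients of a positive coroot in terms of the simple coroots are at most $6$. Thus $\|\mu\|\le\|\lambda\|\le6b$.

(ii). Let $\tau_0$ be the sum of the coroots of the highest roots of the components of $I$. This is a dominant $\Fp$-cocharacter, conjugate to its negative. By \eqref{eq:weights}, its weights on the composition factors of $M$ lie in $[-6b,6b]$. Let $\bar\tau$ be its image in $\bar H$, and let $\zeta$ generate $\mathbb F_p^\times$. By fullness and \ref{F2}, $\bar\tau(\zeta)$ has a preimage in $\Gamma$. Raising this to a large power of $p$ gives a semisimple preimage $s$.

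The preimage $B$ in $H$ of the torus $\bar\tau(k^\times)$ is connected and soluble. A maximal $\Fp$-torus of $C_B(s)$ contains $s$ and maps isomorphically onto $\bar\tau(k^\times)$. Lift $\bar\tau$ to this torus. The lift $\tau$ satisfies $\tau(\zeta)=s$.
\end{proof}

\section{Orbits and directional degrees}
\label{sec:orbits}

The aim of this section is the following estimate.

\begin{thm}
\label{thm:orbit}
Let $L$ be a Lie algebra of dimension $\ell$ over $\Fp$, and let $\Gamma\ne1$ be a group of automorphisms of $L$ acting irreducibly. Let $d\le p/2$. Let $\XX$ be a non-empty $\Gamma$-stable set of non-zero elements $X$ with $(\ad X)^d=0$ and $\exp(\ad X)\in\Gamma$. Let $s=(s_1,\dots,s_r)\in\XX^r$, and let $w$ be the codimension in $L$ of the common centraliser of the $s_i$. Then
\[
|\Gamma\cdot s|\ \ge\ (p/d)^w\,e^{-50r\ell}.
\]
\end{thm}

\subsection{Spaces of polynomials}
Let $M$ be an $\Fp$-space of dimension $m$. By a polynomial on $M$ we mean an element of the symmetric algebra of $M^*$, rather than a function. For $y\in M$, let $\deg_yf$ be the degree in $t$ of $f(x+ty)$. This is additive on products, and $\deg_{y+y'}f\le\deg_yf+\deg_{y'}f$. Hasse derivatives commute with translations, so they do not increase $\deg_y$.

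Fix a spanning subset $\YY$ of $M$. For a subspace $A$ of codimension $n$, regard polynomials on $M/A$ as polynomials on $M$, and put
\[
P_j(A)=\{f\in\Fp[M/A] \mid \deg_yf\le j\text{ for all }y\in\YY\},\qquad
v(A)=\lim_{j\to\infty}\frac{\dim P_j(A)}{j^n}.
\]
The limit exists and is positive and finite. To see this, take coordinates dual to a basis of $M/A$ drawn from the image of $\YY$. The pairs $(\alpha,j)$, with $\alpha$ the lexicographically leading exponent of a non-zero element of $P_j(A)$, form a semigroup. It has $\dim P_j(A)$ elements at level $j$, all in $[0,j]^n\times\{j\}$, and it generates $\mathbb Z^{n+1}$ because $P_1(A)$ contains the affine functions. For such a semigroup the limit is the volume of the associated convex body \cite[Prop.~2.1]{LM}.

Let $A\subseteq B$ be subspaces. Choose coordinates $\xi$ on $M/B$ and complete them to coordinates $(\xi,\omega)$ on $M/A$. For $0\ne f\in\Fp[M/A]$, let $\lead(f)$ be the lexicographically largest monomial in $\omega$ that occurs in $f$, with coefficients taken in $\Fp[\xi]$. For a space $E$ of polynomials, let $\lead(E)$ be the set of these monomials.

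\begin{lem}
\label{lem:lead}
If $E$ is a subspace of $P_j(A)$, then $\dim E\le|\lead(E)|\cdot\dim P_j(B)$.
\end{lem}

\begin{proof}
The coefficient of $\lead(f)$ is a Hasse derivative of $f$, so it lies in $P_j(B)$. Filter $E$ by leading monomials. Each non-zero quotient then embeds in $P_j(B)$.
\end{proof}

The next lemma is a familiar semistability argument.

\begin{lem}
\label{lem:average}
Let a finite group $\Lambda$ act irreducibly on $M$, and let $A,B$ be subspaces. Then $\dim(A\cap\gamma B)\le\dim A\cdot\dim B/m$ for some $\gamma\in\Lambda$.
\end{lem}

\begin{proof}
Fix $B$, and let $\psi(A)$ be the average over $\gamma$ of $\dim(A\cap\gamma B)-\dim A\cdot\dim B/m$. Then $\psi$ is $\Lambda$-invariant, and $\psi(A+A')+\psi(A\cap A')\ge\psi(A)+\psi(A')$. So the sum of all subspaces maximising $\psi$ also maximises $\psi$, and is $\Lambda$-stable. Since $\psi(0)=\psi(M)=0$, we have $\psi\le0$.
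\end{proof}

The following bound is analogous to inequalities for volumes of sections of convex bodies, such as \cite{meyer}.

\begin{prop}
\label{prop:volume}
Suppose $\YY$ is stable under a finite group $\Lambda$ acting irreducibly on $M$. Then $v(A)\le v(0)^{n/m}e^{20m}$ for every subspace $A$ of codimension $n$.
\end{prop}

\begin{proof}
Put $g(x)=40\sqrt{x(m-x)}$ and
\[
\Phi(A)=\log v(A)-\frac nm\log v(0)-g(n).
\]
Since $g\le20m$, it suffices to show that $\Phi\le0$. We have $\Phi(0)=\Phi(M)=0$. Suppose that $\Phi$ attains its maximum at a subspace $A$ with $0<n<m$. By Lemma~\ref{lem:average}, there is a translate $A'$ of $A$ such that $A\cap A'$ and $A+A'$ have codimensions $n+\delta$ and $n-\delta$, where
\[
\delta\ge n(m-n)/m\ge\tfrac12\min(n,m-n).
\]

Choose coordinates $\xi$ on $M/(A+A')$, and complete them to coordinates $(\xi,\omega)$ on $M/A$ and $(\xi,\omega')$ on $M/A'$. Then $(\xi,\omega,\omega')$ are coordinates on $M/(A\cap A')$. For each monomial in $\lead(P_{\delta j}(A))$, choose $f\in P_{\delta j}(A)$ with that leading monomial. The elements of $P_{nj}(A')$ do not involve $\omega$. Hence the spaces $f\cdot P_{nj}(A')$ are linearly independent subspaces of $P_{(n+\delta)j}(A\cap A')$. Together with Lemma~\ref{lem:lead}, this gives
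\[
\dim P_{\delta j}(A)\cdot\dim P_{nj}(A')\le\dim P_{(n+\delta)j}(A\cap A')\cdot\dim P_{\delta j}(A+A').
\]
Let $j\to\infty$. Since $v(A')=v(A)$, we get
\begin{equation}
\label{eq:super}
\frac{v(A)^2}{v(A\cap A')\,v(A+A')}\le\frac{(n+\delta)^{n+\delta}}{n^n\delta^\delta}\le\Big(\frac{em}{\delta}\Big)^{\delta}\le e^{1.3\sqrt{m\delta}}.
\end{equation}
The last step uses $1+\log z\le1.3\sqrt z$.

For $|x-n|<\delta$ we have $x(m-x)\le3\delta m$, so
\[
-g''(x)=10m^2\big(x(m-x)\big)^{-3/2}\ge1.9\,m^{1/2}\delta^{-3/2}.
\]
Therefore $2g(n)-g(n+\delta)-g(n-\delta)\ge1.9\sqrt{m\delta}$. Combining this with \eqref{eq:super} gives $\Phi(A\cap A')+\Phi(A+A')>2\Phi(A)$, a contradiction.
\end{proof}

\subsection{Curves of small degree}
This is where the hypothesis on $d$ enters.

\begin{lem}
\label{lem:curve}
Let $c\colon\mathbb A^1\to M$ be a polynomial map of degree at most $b<p$, defined over $\Fp$. Let $f$ be a polynomial on $M$ with $\deg_{c(\sigma)}f\le i$ for all $\sigma\in\Fp$. Let $f_0(x)$ be the coefficient of $t^i$ in $f(x+tc(0))$. Then
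\[
\deg_{c'(0)}f_0\le\frac{ib}{p-b}.
\]
\end{lem}

\begin{proof}
We may assume $f_0\ne0$. Let $a$ be the degree in $t$ of $f(x+tc(\sigma))$, where $\sigma$ is an indeterminate. The coefficient $g(x,\sigma)$ of $t^a$ has degree at most $ab$ in $\sigma$.

Fix $\sigma_0\in\Fp$. Write $c(\sigma_0+\sigma)=c(\sigma_0)+\sigma c_1(\sigma)$ and $f(x+tc(\sigma_0))=\sum_{l\le i}t^lh_l(x)$. Then
\begin{equation}
\label{eq:expand}
f\big(x+tc(\sigma_0+\sigma)\big)=\sum_{l\le i}t^l\,h_l\big(x+t\sigma c_1(\sigma)\big).
\end{equation}
Every monomial $t^\mu\sigma^\nu$ in the $l$th summand has $\mu-\nu\le l$. So $g$ vanishes to order at least $a-i$ at $\sigma_0$. This holds at all $p$ points, whence $p(a-i)\le ab$. Equivalently, $a-i\le ib/(p-b)$.

Now take $\sigma_0=0$. The terms of \eqref{eq:expand} with $\mu-\nu=i$ add up to $t^if_0(x+t\sigma c'(0))$. Hence $i+\deg_{c'(0)}f_0\le a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orbit}]
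The set $\XX$ spans $L$. Write $P_j^L$ and $v_L$ for the objects attached to $(L,\XX)$, and put $v=v_L(0)$. Let $M=L^r$, and let $\YY$ be the union of the $r$ coordinate copies of $\XX$. Write $P_j^M$ and $v_M$ for the objects attached to $(M,\YY)$. The wreath product $\Gamma\wr\mathfrak S_r$ preserves $\YY$ and is irreducible on $M$. Also $P_j:=P_j^M(0)$ is the $r$th tensor power of $P_j^L(0)$, so $v_M(0)=v^r$.

Let $\Omega=\Gamma\cdot s\subseteq M$. For $s'\in\Omega$ and $X\in L$, put $[X,s']=([X,s'_1],\dots,[X,s'_r])$. Set $\eta=2d(r+1)/p$ and
\[
E_j(s')=\{f\in P_j\mid\deg_{[X,s']}f\le\eta j\text{ for all }X\in\XX\}.
\]
These spaces are permuted transitively by $\Gamma$. We claim that
\begin{equation}
\label{eq:count}
\dim P_j\le(r+1)\,|\Omega|\,\dim E_j(s).
\end{equation}

Let $z$ be the last coordinate on $M\oplus\Fp$, and let $\hat P_j=\bigoplus_{l=0}^jz^lP_j$. For $-1\le i\le(r+1)j$, let $F_i$ consist of those $f\in\hat P_j$ with $\deg_{(s',1)}f\le i$ for all $s'\in\Omega$. Then $F_{-1}=0$, and $F_{(r+1)j}=\hat P_j$ by subadditivity.

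For $f\in F_i$, let $f_{s'}$ be the coefficient of $t^i$ in $f(x+t(s',1))$. This is a Hasse derivative of $f$, so it lies in $\hat P_j$. It is invariant under translation in the direction $(s',1)$, so it is determined by its restriction to $M$. For $X\in\XX$, the curve
\[
c(\sigma)=\big(\exp(\sigma\ad X)s',\,1\big)
\]
has degree less than $d$ and maps $\Fp$ into $\Omega\times\{1\}$. By Lemma~\ref{lem:curve}, the restriction of $f_{s'}$ lies in $E_j(s')$. Thus $F_i/F_{i-1}$ embeds in $\bigoplus_{s'}E_j(s')$. Summing over $i$ gives
\[
(j+1)\dim P_j\le\big((r+1)j+1\big)\,|\Omega|\,\dim E_j(s),
\]
and \eqref{eq:count} follows.

Let $Z$ be the common centraliser of the $s_i$, and let $W=[L,s]\cong L/Z$. Choose coordinates $(\xi,\omega)$ as in Lemma~\ref{lem:lead} for the pair $0\subseteq W$, and write $f\in E_j(s)$ as $\sum_\beta\xi^\beta f_\beta(\omega)$. Translation by $W$ fixes $\xi$. So each $f_\beta$, viewed as a polynomial on $W\cong L/Z$, lies in $P^L_{\lfloor\eta j\rfloor}(Z)$. Now $\lead(f)$ is the leading monomial of some $f_\beta$. Hence Lemma~\ref{lem:lead} gives
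\[
\dim E_j(s)\le\dim P^L_{\lfloor\eta j\rfloor}(Z)\cdot\dim P_j^M(W).
\]
Insert this in \eqref{eq:count}, divide by $j^{r\ell}$ and let $j\to\infty$. By Proposition~\ref{prop:volume}, applied to $L$ and to $M$,
\[
v^r\le(r+1)|\Omega|\,\eta^w\,v_L(Z)\,v_M(W)\le(r+1)|\Omega|\,\eta^w\,v^{w/\ell}\,v^{r-w/\ell}\,e^{20(r+1)\ell}.
\]
The unknown quantity $v$ cancels. Since $(r+1)(2r+2)^w\le e^{3r\ell}$, the theorem follows.
\end{proof}

\section{Saturation and the unipotent radical}
\label{sec:radical}

Let $G$ be a connected reductive $\Fp$-group, put $h=h(G)$, and suppose $p\ge100h$. Let $\Gamma=\Gamma^+$ be a subgroup of $G(\Fp)$. Let $H$ be generated by the $u^t$, where $u$ runs over \emph{all} unipotent elements of $\Gamma$. By Section~\ref{sub:log}, $(H,\Gamma)$ is a $(2h-1)$-system, and the $H$-module $\Lie G$ has degree at most $2h$.

\begin{prop}
\label{prop:radical}
Suppose this system is full. Then $H$ is saturated and $\Gamma=H(\Fp)^+$. Moreover, $\exp X\in\Gamma$ for every nilpotent $X\in\Lie(H)(\Fp)$.
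\end{prop}

\begin{proof}
Let $R=R_u(H)$ and $Q=\Gamma\cap R$, so that $\Gamma/Q=\bar H(\Fp)^+$. Let $U$ be a Sylow $p$-subgroup of $\Gamma$. By \ref{F1}, it lies in a maximal unipotent $\Fp$-subgroup of $G$. So $\fu=\log U$ is a Lie algebra over $\Fp$ and $\fq=\log Q$ is an ideal of $\fu$. Put $N=\exp\fu_k$ and $N_0=\exp\fq_k$.

Using a basis of $\fu$ adapted to a central series, we see that $N$ is generated by the $u^t$ with $u\in U$. Thus $H$ is generated by the $\Gamma$-conjugates of $N$. Let $\fl$ be the span of the $\Gamma$-conjugates of $\fu$. By Lemma~\ref{lem:dense}, both $\fl_k$ and $\fq_k$ are $H$-stable. It follows that $N_0$ is normal in $H$, that $N_0\subseteq R$, and that $[\fl,\fq]\subseteq\fq$. In particular, $N_0$ acts trivially on the $H$-module $W=\fl_k/\fq_k$.

\smallskip
\emph{Step 1: $N/N_0$ maps isomorphically onto a maximal unipotent subgroup $\bar N$ of $\bar H$.}

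Let $M$ be the direct sum of the composition factors over $\Fp$ of the $H$-module $\Lie(G)(\Fp)$. This is an $\bar H$-module, and it contains $L(S)$ for each factor $S$ in Lemma~\ref{lem:factors}. So $U/Q$ acts faithfully on $M$. Hence so does $\fu/\fq$, and $(\fu/\fq)_k$ acts faithfully on $M_k$. The action of $N/N_0$ on $M_k$ is obtained from this action by the matrix exponential, which the logarithm inverts. Thus $N/N_0\to\GL(M_k)$ is a closed immersion, and therefore so is $N/N_0\to\bar H$.

The image $\bar N$ has the Sylow $p$-subgroup $U/Q$ of $\bar H(\Fp)$ as its group of $\Fp$-points, so it is maximal by \ref{F1}. The same description shows that $\exp\colon\Lie\bar N\to\bar N$ is equivariant for the normaliser of $\bar N$ in $\bar H$. Comparing nilpotency classes of maximal unipotent subgroups gives $h(\bar H)\le h$.

\smallskip
\emph{Step 2: $W$ is a semisimple $H$-module.}

Identify $\bar N$ with a subgroup of $\tilde H$. Let $B=T\bar N$ be its normaliser, where $T$ is a maximal $\Fp$-torus. The group $T(\Fp)$ acts on $W$ through $\Gamma/Q$, and $\bar N=N/N_0$ acts rationally. We extend these actions to $B$.

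By Lemma~\ref{lem:weights}(i), the weights of the composition factors of $W$ have norm at most $12h$. A character of $T$ that is trivial on $T(\Fp)$ has the form $(p\theta-1)\chi$, where $\theta$ is the automorphism of the root system defined by Frobenius. If it is non-zero, its norm is at least $p-1$. So characters of norm at most $12h+3$ have distinct restrictions to $T(\Fp)$. Hence the action of $T(\Fp)$ on $W$ extends uniquely to an action of $T$ with weights of norm at most $12h$. Also, a root vector of weight $\beta$ in $\Lie\bar N=(\fu/\fq)_k$ maps $W_\mu$ into $W_{\mu+\beta}$. Since $\bar N$ acts by exponentials, $W$ is now a rational $B$-module.

An $H$-composition series of $W$ is $B$-stable, and its factors $M_i$ are the restrictions to $B$ of simple $\tilde H$-modules. Their highest weights $\lambda$ satisfy $\langle\lambda+\rho,\beta^\vee\rangle\le13h<p$ for all positive roots $\beta$, where $\rho$ is half the sum of the positive roots. By \cite[II.4.7, II.6.17, II.2.12]{jantzen},
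\[
\Ext^1_B(M_i,M_j)=\Ext^1_{\tilde H}(M_i,M_j)=0 .
\]
So the series splits over $B$, hence over $U$, and hence over $\Gamma$, because $U$ has index prime to $p$. By Lemma~\ref{lem:dense} it splits over $H$.

\smallskip
\emph{Step 3: $R=N_0$.}

By Step 2, $R$ acts trivially on $W$. So $R$ centralises each generator $u^t$ modulo $N_0$, and $R/N_0$ is central in $H/N_0$. Suppose $R\ne N_0$. Then $H/N_0$ has a quotient that is a central extension of $\bar H$ by $\Ga$. This extension splits, since $H^2(\bar H,k)=0$ \cite[II.4.11]{jantzen}. We obtain a surjective homomorphism $f\colon H/N_0\to\Ga$.

The restriction of $f$ to $N/N_0=\bar N$ is invariant under $N_\Gamma(U)$, hence under $T(\Fp)$. No root is trivial on $T(\Fp)$, so $f$ vanishes on every root subgroup of $\bar N$. Thus $f$ vanishes on $N$ and its conjugates, a contradiction.

\smallskip
We conclude that $R(\Fp)=Q\subseteq\Gamma$, so $\Gamma=H(\Fp)^+$ by fullness. Moreover $N$ is a maximal unipotent subgroup of $H$. Every unipotent element of $H$ is conjugate into $N$, and every nilpotent element of $\Lie H$ is conjugate into $\Lie N=\fu_k$ \cite[11.10, 14.26]{borel}. Since $N=\exp\fu_k$, the remaining assertions follow.
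\end{proof}

\section{Saturation and simple groups of Lie type}
\label{sec:simple}

In this section we assume $p\ge\exp(6\cdot10^9)$ and put $d=\lfloor e^{-500}p\rfloor$.

\begin{thm}
\label{thm:simple}
Let $S$ be an adjoint $\Fp$-simple group and let $L=L(S)$. Let $\Gamma\subseteq S(\Fp)$ be generated by elements acting on $L$ as $\exp(\ad X)$, where $X\in L$ and $(\ad X)^d=0$. If $\Gamma$ is irreducible on $L$, then $\Gamma=S(\Fp)^+$.
\end{thm}

Clearly $\Gamma\subseteq S(\Fp)^+$. We prove the reverse inclusion by induction on $\dim S$. By Lemma~\ref{lem:factors}, the inductive hypothesis gives:
\begin{equation}
\label{eq:ind}
\text{every $d$-system $(H,\Gamma')$ with $\dim H<\dim S$ is full.}
\end{equation}
Write $S=R_{\Fq/\Fp}S_0$ with $q=p^f$, and put $\ell=\dim_\Fp L$.

\subsection{Groups of bounded rank}
Suppose $\dim S_0\le m_0:=10^4$. Then $\ell=\dim S\le m_0f$. Let $\XX$ be the set of $\Gamma$-conjugates of the non-zero elements $X$ attached to the generators. Each $\ad X$ is $\Fq$-linear and nilpotent, so $(\ad X)^{m_0}=0$. Apply Theorem~\ref{thm:orbit} to an $\Fq$-basis of $L$ contained in $\XX$, with $m_0$ in place of $d$. We get $|\Gamma|\ge(p/m_0)^\ell e^{-50m_0\ell}$. By \ref{F1}, the index of $\Gamma$ in $S(\Fp)^+$ is at most
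\[
\big(2m_0e^{50m_0}\big)^{m_0f}\le q^{0.9}<(q-1)/2 .
\]
Now $\SL_2(q)$ has no non-trivial complex representation of dimension less than $(q-1)/2$. So by \ref{F3}, the simple group $S(\Fp)^+$ acts unfaithfully on the cosets of $\Gamma$. It therefore acts trivially, and $\Gamma=S(\Fp)^+$.

\subsection{Classical groups}
From now on $\dim S_0>10^4$. Then $S_0$ is the adjoint group of $G_0=\SL(V)$, $\SU(V)$, $\Sp(V)$ or $\SO(V)$. Here $V$ has dimension $n>100$ over $F$, where $F=\mathbb F_{q^2}$ in the unitary case and $F=\Fq$ otherwise. Ranks of endomorphisms are taken over $F$.

Put $G=R_{\Fq/\Fp}G_0$ and $\fg=\Lie(G)(\Fp)\subseteq\End_F(V)$. Then $L=\fg/\fz$, where $\fz$ consists of the scalars in $\fg$. The form $\kappa(X,Y)=\tr_\Fp(XY)$ on $\fg$ has radical $\fz$. With $\nu=\dim_\Fp V$, we have
\[
\nu n/3\le\ell\le fn^2 .
\]
Let $\Delta$ be the preimage of $\Gamma$ in $G(\Fp)$. Call $X\in\fg$ \emph{small} if $X^{d+1}=0$, $(\ad X)^d=0$ on $\fg$, and $\exp X\in\Delta$.

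\begin{lem}
There is a non-zero small element. If $X$ is small, then $[X,\fg]\cap\fz=0$.
\end{lem}

\begin{proof}
Suppose $X^{d+1}=0$, and let $\pi$ be the projection onto one Jordan block of $X$. Then $\tr_F([X,Y]\pi)=0$ for all $Y$, while $\tr_F\pi\ne0$ because the block has size less than $p$. So $[X,\fg]\cap\fz=0$.

A non-trivial generator of $\Gamma$ comes from an element of $L$, which has a nilpotent preimage $X\in\fg$. We have $(\ad X)^d\fg\subseteq\fz$, so it remains to check that $X^{d+1}=0$. Over $k$, the Lie algebra of $G_0$ is $\mathfrak{sl}_n$ or the symmetric or exterior square of the natural module. Suppose $X^av\ne0=X^{a+1}v$ with $a>d$. Then $(\ad X)^d$ does not kill $v\cdot X^av$ or $v\wedge X^av$. In $\mathfrak{sl}_n$ it maps $Xv\otimes\phi$ to a matrix of rank one, where $\phi\ne0$ is a linear form vanishing on the image of $X$. Each case is a contradiction.
\end{proof}

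For a set $\XX$ of small elements, the homomorphisms $t\mapsto\exp(tX)$ with $X\in\XX$ define a $d$-system $(H(\XX),\Gamma(\XX))$. Here $H(\XX)\subseteq G$ and $\Gamma(\XX)\subseteq\Delta$, and the module $V$ has degree at most $d$. By \eqref{eq:ind},
\begin{equation}
\label{eq:full}
\text{this system is full if the elements of $\XX$ kill a common non-zero vector.}
\end{equation}

\begin{lem}
\label{lem:fifth}
There is a non-zero small element of rank at most $n/5$.
\end{lem}

\begin{proof}
Suppose not, and let $X\ne0$ be small. The centraliser of $X$ in $\mathfrak{gl}_n$ has dimension at most $n\dim_F\ker X\le4n^2/5$. The formulas for centralisers in classical Lie algebras \cite[\S3]{jantzen2} give $\dim_\Fq[X,\fg]\ge n^2/5-1$ in type $A$, and $\dim_\Fq[X,\fg]\ge n^2/10-n/2$ otherwise. Hence
\begin{equation}
\label{eq:sixth}
\dim_\Fp[X,L]\ge\ell/6\quad\text{for every small }X\ne0.
\end{equation}

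We first find an element of much lower degree. Put $d_1=\min(d,2n)$ and $\lambda=\log(p/d_1)\ge500$. Then $(\ad X)^{d_1}=0$. Let $\Omega$ be the $\Delta$-class of $X$. Theorem~\ref{thm:orbit} with $r=1$ gives $\log|\Omega|\ge(\lambda/6-50)\ell$. On the other hand,
\[
\log|V|=\nu\log p\le\frac{3\ell}{n}(\lambda+\log2n)\le(0.03\lambda+1)\ell .
\]
Every element of $\Omega$ kills a non-zero vector. So some non-zero vector is killed by a subset $\XX\subseteq\Omega$ of size at least $|\Omega|/|V|>e^{8\ell}$. By \eqref{eq:full} and \ref{F2}, a Sylow $p$-subgroup $U$ of $\Gamma(\XX)$ has order at least $|\Gamma(\XX)|^{1/4}>e^{2\ell}$.

Let $D=\lceil\log p\rceil$. The group $U$ preserves a complete flag of $F$-subspaces of $V$. Coarsen it to a flag with $D$ steps, each of dimension at most $\lceil n/D\rceil$. The group induced by $U$ on the associated graded space has order at most
\[
|F|^{n^2/2D}=p^{\nu n/2D}\le e^{3\ell/2}.
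\]
So some $u\ne1$ in $U$ acts trivially on this graded space, and $(u-1)^D=0$. Then $Y=\log u$ satisfies $(\ad Y)^{2D}=0$, and $Y$ is small because $2D\le d$.

By \eqref{eq:sixth} and repeated use of Lemma~\ref{lem:average}, there are $40$ conjugates of $Y$ under $\Delta$ whose common centraliser in $L$ has dimension at most $(5/6)^{40}\ell<\ell/1000$. A second application of Theorem~\ref{thm:orbit} gives
\[
|\Gamma|\ge(p/2D)^{0.999\ell}e^{-2000\ell}\ge p^{0.998\ell}.
\]
Since $|S(\Fp)|\le(p+1)^{\ell+f}\le p^{1.001\ell}$, the index of $\Delta$ in $G(\Fp)$ is at most $p^{0.003\ell}$.

Put $a=\lfloor n/5\rfloor$. Choose subspaces $V'\subseteq V''$ of dimension $a$ and codimension $a$, respectively, with $V''=(V')^\perp$ if $V$ carries a form. The elements $1+Z$, where $Z\in\fg$, $ZV\subseteq V'$ and $ZV''=0$, form a subgroup of $G(\Fp)$ of order at least $q^{a(a-1)/2}\ge p^{\ell/60}$. This subgroup must meet $\Delta$ non-trivially. We obtain a non-zero small element of rank at most $a$, a contradiction.
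\end{proof}

\subsection{Gradings}
\label{sub:gradings}
Let $X$ be any non-zero small element of rank at most $n/5$, and let $\Omega$ be its $\Delta$-class. By irreducibility, $\Omega$ spans $\fg$ modulo $\fz$. So there is $X'\in\Omega$ with $\kappa(X,X')\ne0$, and then $H(\{X,X'\})$ is not unipotent. By \eqref{eq:full} and Lemma~\ref{lem:weights}(ii), this group has a non-trivial $\Fp$-cocharacter $\tau$ with weights on $V$ in $[-6d,6d]$, such that
\[
s:=\tau(\zeta)\in\Gamma(\{X,X'\}).
\]
Here $\zeta$ generates $\mathbb F_p^\times$.

We grade $V$, $\End_F(V)$ and $\fg$ by $\tau$, and write $Y_i$ for the component of weight $i$ of an element $Y$. Since $24d<p-1$, the graded pieces are the eigenspaces of $s$. Note that $\ker X\cap\ker X'\subseteq V_0$. For $i\ne0$, the elements $Y_i$ with $Y\in\Omega$ span $\fg_i$.

\begin{lem}
\label{lem:two}
There is a non-zero small element of rank at most $2$.
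\end{lem}

\begin{proof}
Suppose not. Take $X$ from Lemma~\ref{lem:fifth}, with $X'$ and $\tau$ as above. Let $m>0$ be the largest weight on $\fg$, and put
\[
E_\pm=\{Y\in\fg_{\pm m}\mid\exp Y\in\Delta\}.
\]
The Lie algebra $\fg_m$ is abelian, and any product of more than $12d$ of its elements is zero. So $E_+$ is an $\Fp$-subspace, and likewise $E_-$.

Let $a>0>a'$ be the largest and smallest weights on $V$. Except when $G_0=\SO(V)$ and $\dim V_a=1$, we have $\fg_m=\fg\cap\Hom_F(V_{a'},V_a)$. Its elements have square zero and kill $V_0$, and some non-zero element has rank at most $2$. In the exceptional case $\fg_m=V_a\wedge V_b$, where $b$ is the second largest weight, and all its elements have rank at most $2$. The same applies to $\fg_{-m}$.

In every case the elements of $E_\pm$ are small, since $(\ad Y)^3=0$ for $Y\in\fg_{\pm m}$. Our assumption therefore forces $E_+\ne\fg_m$, and it forces $E_\pm=0$ in the exceptional case. In particular, $E_\pm$ always kills $V_0$. We shall show that $E_+=\fg_m$.

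Let $Y,Z\in\Omega$, and put $\XX=\{X,X',Y,Z\}\cup E_+\cup E_-$. The elements of $\XX$ kill a subspace of codimension at most $4n/5$, so the system is full by \eqref{eq:full}. Put $H=H(\XX)$, $\fh=\Lie(H)(\Fp)$ and $\fr=\Lie(R_u(H))(\Fp)$. Both Lie algebras are graded by $\tau$. Since $\fr$ kills the composition factors of the $H$-module $V$, we have $\kappa(\fr,\fh)=0$. We claim that
\begin{equation}
\label{eq:top}
\fh_{\pm m}=E_\pm+\fr_{\pm m}.
\end{equation}

By symmetry it is enough to treat the sign $+$. Take a maximal $\Fp$-torus of $\bar H$ containing the image of $\tau$. Let $N_m$ be the product of the root subgroups of $\tau$-weight $m$. These commute, so $N_m$ is an $\Fp$-group with $|N_m(\Fp)|=|\fh_m/\fr_m|$, on which $s$ acts by $\bar x\mapsto\bar x^{\zeta^m}$. Let $1\ne\bar x\in N_m(\Fp)$. By fullness, $\langle\bar x\rangle$ is the image of an $s$-stable $p$-subgroup $Q$ of $\Gamma(\XX)$. Choose $Q$ minimal. The Frattini quotient of $Q$ is a sum of eigenlines for $s$, so by minimality it is a single line. Thus $Q=\langle x\rangle$, with $x$ mapping to $\bar x$.

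Let $J$ be the ideal generated by $x-1$ in $\Fp[x]\subseteq\End_F(V)$. The element $s$ acts on $J/J^2$ by $\zeta^m$, so $J$ is generated by an endomorphism of weight $m$. Hence $J^{12d+1}=0$. Therefore $x$ has order $p$, and $\log x\in\fg$ is defined and has weight $m$. That is, $\log x\in E_+$.

If two elements of $E_+$ agree modulo $\fr$, their exponentials agree on the composition factors of $V$, and so have the same image in $\bar H$. Hence the image of $E_+$ in $\fh_m/\fr_m$ has at least $|N_m(\Fp)|$ elements. This proves \eqref{eq:top}.

The ideal $\fr$ depends on $Y$ and $Z$, and we use $\kappa$ to eliminate it. Choose complements $E'_\pm$ in $E_\pm$ to the kernels of the pairing $\kappa\colon E_+\times E_-\to\Fp$. Let $\pi_\pm\colon\fg_{\pm m}\to E'_\pm$ be the linear projections whose kernels are orthogonal to $E'_\mp$. These do not depend on $Y$ and $Z$. By \eqref{eq:top}, $Y_m\equiv y$ and $Z_{-m}\equiv z$ modulo $\fr$, for some $y\in E_+$ and $z\in E_-$. As $\fr$ is orthogonal to $\fh$,
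\[
\kappa(Y_m,Z_{-m})=\kappa(y,z)=\kappa(\pi_+y,\pi_-z)=\kappa(\pi_+Y_m,\pi_-Z_{-m}).
\]
By bilinearity, the non-degenerate pairing $\kappa\colon\fg_m\times\fg_{-m}\to\Fp$ factors through $\pi_+\times\pi_-$. So $\pi_+$ is injective and $E_+=\fg_m$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Take a non-zero small element $X$ of rank at most $2$, and let $\Omega$, $X'$ and $\tau$ be as in Section~\ref{sub:gradings}. For $Y\in\Omega$, put $\Gamma'=\Gamma(\{X,X',Y\})$. The sum of the images of $X,X',Y$ has dimension at most $6$, and their common kernel has codimension at most $6$. So $V=V'\oplus V''$, where $V'$ is $\Gamma'$-stable of dimension at most $12$ and $\Gamma'$ is trivial on $V''$.

Regard $\Gamma'$ as a subgroup of $R_{F/\Fp}\GL(V')$, and let $H'$ be generated by the $u^t$ for all unipotent $u\in\Gamma'$. Then $(H',\Gamma')$ is a $23$-system, and $\dim H'\le288f<\dim S$. It is full by \eqref{eq:ind}, so Proposition~\ref{prop:radical} applies. Now $\tau$ is a cocharacter of $H'$ and $Y\in\Lie(H')(\Fp)$. Thus each $Y_i$ with $i\ne0$ is a nilpotent element of $\Lie(H')(\Fp)$, and $\exp Y_i\in\Gamma'\subseteq\Delta$.

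Let $N^\pm$ be the unipotent radicals of the opposite proper parabolic subgroups of $G$ defined by $\tau$. The group $N^+(\Fp)$ has a filtration with quotients $\fg_i$ for $i>0$, and the elements $\exp Y_i$ with $Y\in\Omega$ generate each quotient. So $N^+(\Fp)\subseteq\Delta$, and likewise $N^-(\Fp)\subseteq\Delta$. By \ref{F3}, $\Gamma=S(\Fp)^+$.
\end{proof}

Theorem~\ref{thm:simple} and Lemma~\ref{lem:factors} give the following.

\begin{cor}
\label{cor:full}
With $p$ and $d$ as in this section, every $d$-system is full.
\end{cor}

\section{Proofs of Theorems~\ref{thm:main} and \ref{thm:nori} and their corollaries}
\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $u\in\mathcal U$, the element $X=\log u$ satisfies $X^d=0$. Hence $(\ad X)^{2d-1}=0$ and $\Ad(u^t)=\exp(t\ad X)$. So $(H,\Gamma)$ is a $(2d-1)$-system. Since $p\ge Cd$, it is full by Corollary~\ref{cor:full}. The kernel of $\Gamma\to\bar H(\Fp)^+$ is a $p$-group, and it equals $O_p(\Gamma)$ by \ref{F2}.
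\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lie}]
(i). Extend scalars to an algebraically closed field and pass to the sum of the composition factors. This is a faithful module for $\Gamma/O_p(\Gamma)$, and it can be written over a finite field. Restrict scalars to $\Fp$. None of these operations increases degrees, so Theorem~\ref{thm:main} and \ref{F2} apply.

(ii). We may assume $a\ge1$. Suppose $u$ has order $p^a$ and degree at most $p^a/2C$. Then $v=u^{p^{a-1}}$ has degree at most $\lceil p/2C\rceil$. As $v\ne1$, we have $p>2C$, so this degree is at most $p/C$. The normal closure of $v$ has no non-trivial normal $p$-subgroup. Applying (i) to it contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nori}]
(i). Let $H$ be generated by the $u^t$ for all unipotent $u\in\Gamma$. The system $(H,\Gamma^+)$ is full by Corollary~\ref{cor:full}. By Proposition~\ref{prop:radical}, $H$ is saturated and $H(\Fp)^+=\Gamma^+$. The group $\Gamma$ normalises $H$, and $\Gamma H/H$ has order prime to $p$. So every unipotent element of $\Gamma H$ lies in $H$. Hence $\Gamma^\sat=\Gamma H$ and $\Gamma^\sat(\Fp)^+=\Gamma^+$. Finally, $R_u(H)(\Fp)=O_p(\Gamma^+)=O_p(\Gamma)$ by \ref{F2}.

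(ii). If $\Gamma=\Gamma^+$, then $\Gamma^\sat=H$ is generated by unipotent elements, and (i) recovers $\Gamma$ from it. Conversely, let $K$ be a saturated $\Fp$-subgroup generated by unipotent elements. Then $K$ is connected and $\bar K$ is semisimple. Put $H=(K(\Fp)^+)^\sat\subseteq K$. Since $H(\Fp)$ contains a Sylow $p$-subgroup of $K(\Fp)$, \ref{F1} shows that $H$ contains a maximal unipotent $\Fp$-subgroup of $K$. The $K(\Fp)$-conjugates of this subgroup generate $K$, and $K(\Fp)$ normalises $H$. Hence $H=K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cr}]
A $G$-completely reducible subgroup has no non-trivial normal unipotent subgroup \cite[Prop.~4.1]{serre2}. Conversely, suppose $O_p(\Gamma)=1$. Choose an $\Fq$-structure on $G$ with $\Gamma\subseteq G(\Fq)$, and put $G'=R_{\Fq/\Fp}G$. By Theorem~\ref{thm:nori}(i) and \ref{F1}, the saturation of $\Gamma$ in $G'$ has reductive identity component. By \cite[Thm.~5.3]{serre2}, this is equivalent to $\Gamma$ being $G'$-completely reducible. Over $k$, the group $G$ is a direct factor of $G'$, and complete reducibility passes to projections \cite[Lem.~2.12]{BMR}.
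\end{proof}

\begin{ex}
\label{ex:alt}
The alternating group $A_p$ is generated by $p$-cycles. It acts faithfully on the non-trivial composition factor of its permutation module over $\Fp$, which has dimension $p-2$. For $p\ge7$ it is not of Lie type in characteristic $p$. So the conclusion of Theorem~\ref{thm:main} fails for $d=p-2$, and that of Theorem~\ref{thm:nori} fails for $G=\GL_{p-2}$. Thus neither bound can be replaced by one that grows more slowly than linearly. Our method does not determine the best value of $C$.
\end{ex}

\begin{rem}
Theorem~\ref{thm:nori}(ii) includes twisted groups. For instance, when $p\ge Cn$, the saturation of $\SU_n(p)$ in $\SL_n$ is $\SL_n$. This differs from \cite[Thm.~6.5(iii)]{BBLMR}, where the saturation is stated to be the centraliser of the graph automorphism. The argument there assumes that the twisted group lies in that centraliser, which is not the case for $\SU_n(p)$ with $n\ge3$.
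\end{rem}

\end{document}
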